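# Semiprojective approximation in dimension two: a negative answer to the nuclear form of Blackadar's question

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the space of $n$-dimensional irreducible representations of an exact semiprojective $C^*$-algebra has covering dimension at most one. Consequently, $C(X)$ is an inductive limit of nuclear semiprojective $C^*$-algebras if and only if $\dim X\le 1$. This answers the nuclear form of Blackadar's question on shape systems in the negative. We also prove that $C(S^2)$ and $C(\mathbb T^2)$ are inductive limits of semiprojective $C^*$-algebras, which therefore cannot be chosen exact.

## 1. Introduction

Every compact metric space is an inverse limit of absolute neighbourhood retracts (ANRs). The noncommutative ANRs are the semiprojective $C^*$-algebras, and the basic problem of noncommutative shape theory is whether there are enough of them. It goes back to Blackadar [Bl1, 4.4], and appears in two forms as Problem LXXXVIII of [STW].

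1. Is every separable $C^*$-algebra an inductive limit of semiprojective $C^*$-algebras?
2. Is every separable nuclear $C^*$-algebra an inductive limit of nuclear semiprojective $C^*$-algebras?

Bunke [Bu] recently raised the variant of (2) for nuclear quasidiagonal algebras.

**Previous results.** Loring and Shulman [LS] showed that cones are inductive limits of projective $C^*$-algebras. Thiel [Th1] extended this to all algebras of trivial shape. In [Th2] he showed that the class of limits of semiprojective algebras is closed under shape domination, and deduced that it contains the stabilized algebra $C_0(\mathbb R^2)\otimes\mathcal K$. By Enders' theorem [En2], UCT Kirchberg algebras are limits of nuclear semiprojective algebras. To my knowledge, no counterexample to (2) was known, and (1) was open for $C(S^2)$ and $C(\mathbb T^2)$.

Write $\operatorname{Prim}_n(D)$ for the space of equivalence classes of $n$-dimensional irreducible representations of $D$. A semiprojective algebra $D$ satisfies $\dim\operatorname{Prim}_n(D)\le1$ if it is commutative (Sørensen and Thiel [ST]) or, more generally, subhomogeneous (Enders [En1]). Some hypothesis is needed: $C^*(F_2)$ is semiprojective and has character space $\mathbb T^2$.

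**New results.** We show that exactness suffices.

**Theorem A.** *If $D$ is an exact semiprojective $C^*$-algebra, then $\dim\operatorname{Prim}_n(D)\le 1$ for every $n\geq 1$.*

**Corollary B.** *If $A$ is an inductive limit of exact semiprojective $C^*$-algebras, then every approximately subhomogeneous quotient of $A$ has decomposition rank at most one. In particular:*

1. *For compact metrizable $X$, the algebra $C(X)$ is an inductive limit of nuclear (or of exact) semiprojective $C^*$-algebras if and only if $\dim X\le1$.*
2. *The contractible algebra $C_0([0,1]^2\setminus\{0\})$ is not such a limit.*
3. *There are simple unital AH algebras that are not such limits.*

Thus question (2) and its quasidiagonal variant have negative answers, and the main theorem of [Th1] has no nuclear analogue. Without nuclearity, the two basic two-dimensional examples can be approximated.

**Theorem C.** *The algebra $C(S^2)$ is an inductive limit of semiprojective $C^*$-algebras. So is $C(X\times\mathbb T)$ for every compact metrizable $X$ with $\dim X\le1$, and in particular $C(\mathbb T^2)$.*

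The sphere and the torus therefore separate the two forms of the question. We do not settle question (1) in general.

**Method.** If $\dim\operatorname{Prim}_n(D)\ge2$, homotopy lifting gives many inequivalent Toeplitz-like representations of $D$. Semiprojectivity lets us glue $s$ of negative index to $s$ of positive index, each with multiplicity $b$, along an arbitrary unitary in $U(sb)$. A Borsuk–Ulam argument with the Pauli group shows that a fixed corner retains all $s^2b^2$ parameters of this unitary. Exactness allows only $O(sb^2)$ parameters. Theorem C is proved by an independent, explicit construction.

## 2. Conventions and quoted results

Semiprojective algebras are separable, and inductive limits are sequential. Semiprojectivity is unaffected by unitization, and for unital algebras it can be tested with unital maps [Bl1, Lo]. We use the following results.

**Homotopy lifting** [Bl2, Theorem 5.1]. If $D$ is semiprojective, a path of homomorphisms $D\to B/I$ lifts to a path of homomorphisms $D\to B$, starting at any given lift of its initial point.

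**Brown–Douglas–Fillmore** [BDF]. Essentially normal operators $T$ are classified, up to unitary equivalence modulo compacts, by their essential spectrum and the function $\lambda\mapsto\operatorname{ind}(T-\lambda)$. Every nonempty compact $X\subset\mathbb C$ occurs, with arbitrary indices on the bounded components of $\mathbb C\setminus X$.

**Traces on exact algebras.** Exactness passes to subalgebras and quotients and implies local reflexivity (Kirchberg; see [BO, Chapter 9]). If $A$ is separable and locally reflexive and $\tau$ is an amenable trace, then $\pi_\tau(A)''$ is hyperfinite [Br, Theorems 3.2.2 and 4.3.3]. Limits of normalized traces of finite-dimensional representations are amenable.

**Localization** (see [AP]). All cohomology has coefficients in $\mathbb F_2$. Let $G$ be an elementary abelian $2$-group and $Y$ a finite $G$-CW complex. Then $H_G^*(Y)\to H^*_G(Y^G)$ becomes an isomorphism after inverting the nonzero elements of $H^1(BG)$. If $M$ is a closed smooth $G$-manifold whose fixed set $F$ has normal bundle $\nu$, then in this localization
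$$\int_M\gamma=\int_F \gamma|_F\,/\,e_G(\nu)\qquad(\gamma\in H_G^*(M)).$$

**Decomposition rank** [Wi1]. A separable subhomogeneous algebra $A$ has decomposition rank $\max_n\dim\operatorname{Prim}_n(A)$.

## 3. A lower bound for covering numbers

Fix positive integers $s,L,R_1,\dots,R_{2s}$. For $b=2^\ell$ put
$$\mathcal H_b=\bigoplus_{i=1}^{2s}\mathbb C^{R_i}\otimes\mathbb C^b,\qquad W_b=B(\mathcal H_b)^L,\qquad Z_b=U(sb),\qquad d=\dim Z_b=s^2b^2 .$$
Let $\varepsilon_i$ be the projection onto the $i$th summand of $\mathcal H_b$. Regard $W_b$ as a real Euclidean space, with norm and orthogonal projections
$$|y|^2=\frac1b\sum_l\operatorname{Tr}(y_l^*y_l),\qquad c_i(y)=\big((1-\varepsilon_i)y_l\varepsilon_i\big)_l .$$
An element $g=(g_1,\dots,g_{2s})\in U(b)^{2s}$ acts on $\mathcal H_b$ by $\bigoplus_i1\otimes g_i$, on $W_b$ by conjugation, and on $Z_b$ by
$$g\cdot U=\operatorname{diag}(g_{s+1},\dots,g_{2s})\,U\,\operatorname{diag}(g_1,\dots,g_s)^* .$$

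**Proposition 3.1.** *There is a constant $C_1$, independent of $b$, with the following property. Let $\Psi:Z_b\to W_b$ be continuous and equivariant, and suppose that $|c_i(\Psi(U))|^2\ge\frac12$ for all $U$ and all $i\le s$. Then, for every $\omega>0$, at least $(C_1\omega)^{-d}$ balls of radius $\omega$ are needed to cover $\Psi(Z_b)$.*

We need two topological lemmas.

**Lemma 3.2.** *Let $G$ be an elementary abelian $2$-group, and let $M$ be a closed connected smooth $G$-manifold with connected fixed set $F$. Let $f:M\to Y$ be an equivariant map to a finite $G$-CW complex. If $f^*:H^{\dim F}(Y^G)\to H^{\dim F}(F)$ is nonzero, then $\dim Y\ge\dim M$.*

*Proof.* Choose $\alpha\in H^{\dim F}(Y^G)$ with $f^*\alpha\neq0$. By localization, some $\beta\in H_G^j(Y)$ restricts to $c\otimes\alpha$, where $c\in H^*(BG)$ is a product of nonzero linear forms. The restriction $e_0$ of $e_G(\nu)$ to a point of $F$ is also such a product. Since $f^*\alpha$ has top degree,
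$$\int_Mf^*\beta=c/e_0\ne0 .$$

This class lies in $H^{j-\dim M}(BG)$, so it remains nonzero on the $(j-\dim M)$-skeleton of $BG$. Suppose $\dim Y<\dim M$. The part of the Borel construction of $Y$ over that skeleton then has dimension less than $j$, so $\beta$ vanishes on it. This contradicts naturality of integration along the fibre. ∎

The $b^2$ Pauli matrices are the $\ell$-fold tensor products of $1$ and the three $2\times2$ Pauli matrices. They form an orthonormal basis of $M_b$ for the normalized trace, and any two commute or anticommute. Modulo scalars they form a group $\Pi\cong(\mathbb Z/2)^{2\ell}$. Let $G=G_0\times G_1$, where

- $G_0=\{\pm1\}^s\times\Pi$ acts through $(\epsilon_1\sigma,\dots,\epsilon_s\sigma,\epsilon_1\sigma,\dots,\epsilon_s\sigma)$;
- $G_1=\{\pm1\}^s$ acts through $(\epsilon_1,\dots,\epsilon_s,1,\dots,1)$.

Common scalars act trivially on $Z_b$ and $W_b$, so this defines actions of $G$ on both spaces.

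**Lemma 3.3.** *Let $Y\subset W_b$ be an invariant subset that is a finite $G$-CW complex, and suppose $c_i(y)\neq0$ for all $y\in Y$ and $i\le s$. If there is a $G$-map $Z_b\to Y$, then $\dim Y\ge d$.*

*Proof.* The fixed set $Z_b^{G_0}$ is the torus $\mathbb T^s$ of block-diagonal unitaries with scalar blocks. The group $G_1$ acts on it by changing signs.

If $y\in Y^{G_0}$, then $\varepsilon_jy\varepsilon_i=0$ unless $j\equiv i \pmod s$. Hence $c_i(y)=\varepsilon_{s+i}y\varepsilon_i$, and $\epsilon\in G_1$ multiplies this nonzero vector by $\epsilon_i$. So $G_1$ acts freely on $Y^{G_0}$.

Take $h\ge\dim W_b$ and put $S=(S^h)^s$. Let $G_1$ act antipodally on the factors of $S$, and let $G_0$ act trivially. Consider the induced $G_0$-map
$$M=(Z_b\times S)/G_1\longrightarrow\widetilde Y=(Y\times S)/G_1 .$$
On $G_0$-fixed sets it is a map of bundles with fibre $S$, covering $\mathbb T^s/G_1\to Y^{G_0}/G_1$.

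Let $\xi_i$ be the real line bundle over $Y^{G_0}/G_1$ associated with the $i$th sign. The class $\prod_i w_1(\xi_i)$ pulls back to the top class of $\mathbb T^s/G_1$. The space $\widetilde Y^{G_0}$ is the fibre product of the sphere bundles of the $\xi_i^{\oplus(h+1)}$. Their Euler classes vanish for dimension reasons, so the Gysin sequence gives classes $u_i\in H^h(\widetilde Y^{G_0})$ whose product restricts to the top class of $S$.

Thus $\prod_i w_1(\xi_i)u_i$ pulls back to the top class of the connected manifold $M^{G_0}$. Lemma 3.2 gives $\dim Y+sh\ge d+sh$. ∎

We pass from dimension to covering numbers with a random grid, following an idea of Lindenstrauss and Weiss [LW].

*Proof of Proposition 3.1.* Tensor products of matrix units with Pauli matrices, together with their multiples by $\sqrt{-1}$, give real orthonormal coordinates $y_1,\dots,y_m$ on $W_b$. In these coordinates $G$ acts by sign changes. Here $m=\kappa d$, where $\kappa=2L(\sum R_i)^2/s^2$ is independent of $b$.

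Put $a=1/(5\sqrt m)$. Choose $t_1,\dots,t_m$ independently and uniformly in $(0,a)$, and set
$$\Lambda_\nu=\{x\in\mathbb R:|x|\in t_\nu+a\mathbb Z\}.$$
Call $y$ *bad* if $y_\nu\in\Lambda_\nu$ for at least $d$ indices $\nu$.

Fix a ball with centre $y^0$ and radius $\omega$. Let $\delta_\nu\in[-a/2,a/2)$ be the residue of $|y_\nu^0|-t_\nu$ modulo $a$. These variables are independent and uniform. If the ball contains a bad point, then $\sum_{\nu\in I}\delta_\nu^2\le\omega^2$ for some set $I$ of $d$ indices. The unit ball of $\mathbb R^d$ has volume at most $(2\pi e/d)^{d/2}$, so this happens with probability at most
$$2^m\left(\frac\omega a\sqrt{\frac{2\pi e}{d}}\right)^d=(C_1\omega)^d,\qquad C_1=5\cdot2^\kappa\sqrt{2\pi e\kappa}.$$

Suppose fewer than $(C_1\omega)^{-d}$ balls cover $\Psi(Z_b)$. Then we can choose the $t_\nu$ so that $\Psi(Z_b)$ contains no bad point. By compactness there is $\eta>0$ such that each $y\in\Psi(Z_b)$ satisfies $\operatorname{dist}(y_\nu,\Lambda_\nu)\le\eta$ for fewer than $d$ indices.

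Choose odd continuous functions $r_\nu:\mathbb R\to\mathbb R$ that satisfy $|r_\nu(x)-x|\le2a$ and take values in $a\mathbb Z$ outside the $\eta$-neighbourhood of $\Lambda_\nu$. The map $r=(r_\nu)_\nu$ is $G$-equivariant. Let $Y$ be the union of those closed cubes of the lattice $a\mathbb Z^m$ whose relative interiors meet $r\Psi(Z_b)$. It is a finite $G$-CW complex of dimension less than $d$.

Every point of $Y$ is within $3a\sqrt m=3/5<1/\sqrt2$ of $\Psi(Z_b)$. Hence no $c_i$ with $i\le s$ vanishes on $Y$. This contradicts Lemma 3.3. ∎

## 4. A criterion for non-exactness

We keep the notation of Section 3. The next lemma is a form of the usual estimate for microstates of hyperfinite algebras; compare [Ju].

**Lemma 4.1.** *Let $A$ be a separable unital exact $C^*$-algebra, with projections $e_1,\dots,e_{2s}$ summing to $1$ and an $L$-tuple $x$ of contractions. Let $\Theta_b\subset W_b$ consist of the tuples $\theta(x)$, where $\theta$ is a representation on $\mathcal H_b$ with $\theta(e_i)=\varepsilon_i$. There are constants $C_2$ and $M(\omega)$, independent of $b$, such that for $0<\omega<1$ the set $\Theta_b$ can be covered by*
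$$M(\omega)\,(C_2/\omega)^{b^2\sum_iR_i^2}$$
*balls of radius $\omega$.*

*Proof.* Put $\Gamma_b=\prod_iU(R_ib)$, and fix a metric on the compact space of tracial states of $A$. We claim that there is $\delta>0$, independent of $b$, such that whenever two representations $\theta,\theta'$ as above have $\delta$-close normalized traces, some $g\in\Gamma_b$ satisfies
$$|g\theta(x)g^*-\theta'(x)|\le\omega/2.$$

Otherwise, take a sequence of counterexamples with $\delta\to0$. They define two homomorphisms from $A$ into a tracial ultraproduct of matrix algebras, both inducing the same amenable trace $\tau$. These extend to trace-preserving embeddings of the hyperfinite algebra $\pi_\tau(A)''$.

The ultraproduct is a finite factor, so the two embeddings are unitarily equivalent on each finite-dimensional subalgebra. By a diagonal argument they are unitarily equivalent. The implementing unitary commutes with the $\varepsilon_i$, so it lifts to a sequence of block-diagonal unitaries. This contradicts the choice of the sequence and proves the claim.

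Cover the trace space by $M(\omega)$ sets of diameter less than $\delta$. Then $\Theta_b$ lies within $\omega/2$ of at most $M(\omega)$ orbits of $\Gamma_b$.

Volume comparison and the exponential map give an $\eta$-net in $U(k)$, for the operator norm, with at most $(1+2\pi/\eta)^{k^2}$ elements. The map $g\mapsto g\theta(x)g^*$ has Lipschitz constant at most $2(L\sum R_i)^{1/2}$. The estimate follows. ∎

**Proposition 4.2.** *Let $D$ be unital and semiprojective. Let $\rho_1,\dots,\rho_s$ be unital representations on a separable Hilbert space $H^+$, and $\rho_{s+1},\dots,\rho_{2s}$ unital representations on a separable Hilbert space $H^-$. Put $E=(\bigoplus_i\rho_i)(D)$. Assume the following.*

- *(a) There is a direct sum $\sigma$ of finite-dimensional representations, acting on $H=H^+\oplus H^-$, such that $(\rho_i\oplus\rho_j)(x)-\sigma(x)$ is compact for all $x\in D$ and $i\le s<j$.*
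- *(b) $E$ contains a partial isometry $(w_i)_i$ whose components are Fredholm, with negative index for $i\le s$ and positive index for $i>s$.*
- *(c) For each $i$, the projections $1-w_iw_i^*$ and $1-w_i^*w_i$, placed in the $i$th coordinate, belong to $E$.*
- *(d) The numbers $R_i=\dim(\ker w_i+\ker w_i^*)$ satisfy $\sum_iR_i^2<s^2$.*

*Then $D$ is not exact.*

*Proof.* **Step 1: gluing.** Let $V$ be the universal unital $C^*$-algebra generated by projections $P_1,\dots,P_{2s}$ with
$$P_1+\dots+P_s=1=P_{s+1}+\dots+P_{2s}.$$
The formula $\iota(x)=\sum_i\rho_i(x)\otimes P_i$ defines a unital homomorphism $D\to B(H)\otimes V$ that factors through $E$. By (a),
$$\iota(x)-\sigma(x)\otimes1\in\mathcal K(H)\otimes V.$$

Choose finite-rank projections $F_k$ that increase to $1$ and commute with $\sigma$. Then $F_k\otimes1$ asymptotically commutes with $\iota(D)$. Semiprojectivity gives, for large $k$, homomorphisms $\psi_k:D\to B(F_kH)\otimes V$ such that
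$$\|\psi_k(x)-(F_k\otimes1)\iota(x)(F_k\otimes1)\|\to0\qquad(x\in D).$$
With $N_k=\psi_k(D)$, we obtain a unital homomorphism $E\to\prod N_k/\bigoplus N_k$.

Let $f_i$ be the projection onto $\ker w_i+\ker w_i^*$. By (c), it belongs to $E$ when placed in the $i$th coordinate. By the standard perturbation lemmas, for large $k$ we can lift:

- the $f_i$ to mutually orthogonal projections $e_i\in N_k$;
- the projections $1-w_iw_i^*$ and $1-w_i^*w_i$ to subprojections $p_i$ and $q_i$ of $e_i$;
- the element $(w_i)_i$ to a partial isometry $w\in N_k$ with $1-ww^*=\sum p_i$ and $1-w^*w=\sum q_i$.

As $k\to\infty$, the lifts $e_i,p_i,q_i$ converge to $f_i\otimes P_i$, $(1-w_iw_i^*)\otimes P_i$ and $(1-w_i^*w_i)\otimes P_i$.

Fix a large $k$. After conjugating $N_k$ by a unitary in the unitization of $\mathcal K(H)\otimes V$, we may assume that $e_i=f_i\otimes P_i$. Call the resulting algebra $N$. It is a quotient of $D$. Put
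$$e=\sum_ie_i,\qquad A=eNe,\qquad L=2s\operatorname{rank}F_k,\qquad x=(ew^le)_{0\le l<L}.$$
All of these are now fixed, independently of $b$.

**Step 2: an equivariant family.** Let $\kappa_i:\mathbb C^b\to\mathbb C^{sb}$ be the $i$th coordinate inclusion. For $U\in Z_b$, define a representation $\lambda_U$ of $V$ by
$$\lambda_U(P_i)=U\kappa_i\kappa_i^*U^*,\qquad\lambda_U(P_{s+i})=\kappa_i\kappa_i^*\qquad(i\le s).$$
Identify $f_iH$ with $\mathbb C^{R_i}$. Define $J_U:\mathcal H_b\to H\otimes\mathbb C^{sb}$ to be $1\otimes U\kappa_i$ on the $i$th summand and $1\otimes\kappa_i$ on the $(s+i)$th summand. This is an isometry onto the range of $(\mathrm{id}\otimes\lambda_U)(e)$. Hence
$$\theta_U=J_U^*(\mathrm{id}\otimes\lambda_U)(\cdot)J_U$$
is a representation of $A$ with $\theta_U(e_i)=\varepsilon_i$.

For $g\in U(b)^{2s}$, put $g'=\operatorname{diag}(g_{s+1},\dots,g_{2s})$. Then $\lambda_{g\cdot U}=\operatorname{Ad}(g')\lambda_U$ and $J_{g\cdot U}=(1\otimes g')J_Ug^*$. So $\Psi(U)=\theta_U(x)$ is continuous and equivariant.

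**Step 3: the index forces off-diagonal entries.** Work in the representation $\mathrm{id}\otimes\lambda_U$ of $N$, and write $\|\cdot\|_2$ for the unnormalized Hilbert–Schmidt norm. For $i\le s$,
$$\operatorname{Tr}(1_N)\le Lb/2,\qquad\operatorname{Tr}p_i-\operatorname{Tr}q_i=-b\operatorname{ind}w_i\ge b .$$

Since $p_i\le1_N-ww^*$, telescoping gives $\sum_{l<L}w^lp_iw^{*l}\le1_N$. The numbers $\|w^lp_i\|_2$ are nonincreasing, so
$$\|w^Lp_i\|_2^2\le b/2,\qquad\sum_{l<L}\|q_iw^lp_i\|_2^2\le\operatorname{Tr}q_i .$$
With $q=1_N-w^*w$, a second telescoping sum gives
$$\sum_{l<L}\|qw^lp_i\|_2^2=\operatorname{Tr}p_i-\|w^Lp_i\|_2^2 .$$
Subtracting, we get $\sum_{l<L}\|(q-q_i)w^lp_i\|_2^2\ge b/2$. Since $q-q_i\le e-e_i$ and $p_i\le e_i$, it follows that $|c_i(\Psi(U))|^2\ge\frac12$.

**Step 4: comparison.** If $D$ were exact, $A$ would be exact. Proposition 3.1 and Lemma 4.1 would give
$$(C_1\omega)^{-s^2b^2}\le M(\omega)(C_2/\omega)^{b^2\sum R_i^2}.$$
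Take $b^2$-th roots, let $b\to\infty$, and then let $\omega\to0$. This yields $s^2\le\sum R_i^2$, contradicting (d). ∎

## 5. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* We may assume that $D$ is unital. Suppose that $D$ is semiprojective and $\dim\operatorname{Prim}_n(D)\ge2$. We verify the hypotheses of Proposition 4.2.

**Step 1: a disc.** As in [ST], we start from a small embedded circle.

The compact space of unital homomorphisms $D\to M_n$ is an ANR. Indeed, semiprojectivity extends a homomorphism $D\to C(Z_0,M_n)$ to a neighbourhood of $Z_0$ in any compact metric space containing it. The irreducible representations form an open subset $\operatorname{Irr}_n(D)$, which is a principal $PU(n)$-bundle over the locally compact metrizable space $\operatorname{Prim}_n(D)$. So $\operatorname{Prim}_n(D)$ is locally contractible.

A compact ANR is a finite union of arbitrarily small Peano continua. Taking images, we can write $\operatorname{Prim}_n(D)$ as a countable union of Peano continua, each contractible within $\operatorname{Prim}_n(D)$. By the countable sum theorem, one of them has dimension at least two. A Peano continuum containing no simple closed curve is a dendrite and has dimension at most one (see [Na]). Hence $\operatorname{Prim}_n(D)$ contains a null-homotopic simple closed curve.

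We thus have a map from the closed unit disc $\mathbb D$ to $\operatorname{Prim}_n(D)$ that is injective on the boundary. Lifting it to $\operatorname{Irr}_n(D)$ gives a unital homomorphism $\varphi:D\to C(\mathbb D,M_n)$.

By the Stone–Weierstrass theorem for type I algebras [Di, §11.1], $D$ maps onto the section algebra of the matrix bundle over the compact image of $\mathbb D$. Using Tietze's theorem, we can therefore find $z\in D$ and $\zeta\in C(\mathbb D)$ with
$$\varphi(z)=\zeta1_n,\qquad\zeta(\lambda)=\lambda\quad\text{for }|\lambda|=1 .$$

**Step 2: Toeplitz-like representations.** Let $T$ be an essentially normal operator on a Hilbert space $H_T$, with essential spectrum in $\mathbb D$. Composing $\varphi$ with the functional calculus gives a homomorphism $\tau_T$ from $D$ to the Calkin algebra of $H_T\otimes\mathbb C^n$. The path $(\tau_{tT})_{0\le t\le1}$ starts at a map with a unital lift. By homotopy lifting, $\tau_T$ lifts to a unital representation.

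For $0<r<1$, put
$$O_r=\{|\zeta|<r\},\qquad X_r=\{|\zeta|=r\}.$$
These sets are nonempty, because $\zeta$ has a zero. The set $O_r$ is open in $\mathbb C$ and has boundary in $X_r$, so it is a union of bounded components of $\mathbb C\setminus X_r$.

For $\frac12<r<1$, choose essentially normal operators $T_r^\pm$ with essential spectrum $X_r$, with index $\mp1$ on $O_r$ and index $0$ on the rest of $\mathbb C\setminus X_r$. Let $\pi_r^\pm$ be a unital lift of $\tau_{T_r^\pm}$. Then
$$\pi_r^\pm(z^*z)-r^2\ \text{ is compact.}\tag{5.1}$$

Let $S$ be the unilateral shift. Let $\Delta$ be a diagonal operator whose spectrum and essential spectrum are $\mathbb D\setminus O_{1/2}$. The Brown–Douglas–Fillmore theorem gives unitary equivalences modulo compacts
$$T_r^+\oplus\Delta\sim S\oplus\Delta,\qquad T_r^-\oplus\Delta\sim S^*\oplus\Delta,\qquad S\oplus\Delta\oplus S^*\oplus\Delta\sim\Delta .$$
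The representation $\nu(x)=\varphi(x)(\Delta)$ is a direct sum of $n$-dimensional representations.

Conjugate $\pi_r^+\oplus\nu$ to a lift $\rho_r^+$ of $\tau_{S\oplus\Delta}$, and $\pi_r^-\oplus\nu$ to a lift $\rho_r^-$ of $\tau_{S^*\oplus\Delta}$. All the sums $\rho_r^+\oplus\rho_{r'}^-$ are compact perturbations of a single unitary conjugate $\sigma$ of $\nu$. Since $\zeta(\Delta)$ is invertible, $\rho_r^\pm(z)$ is Fredholm of index $\mp n$.

There are uncountably many radii. So for some $R$, infinitely many of them satisfy
$$\dim\ker\rho_r^\pm(z)+\dim\ker\rho_r^\pm(z)^*\le R$$
for both signs. Choose $s>2R^2$ and distinct such radii $r_1,\dots,r_{2s}$. Put $\rho_i=\rho_{r_i}^+$ for $i\le s$ and $\rho_i=\rho_{r_i}^-$ for $i>s$. Then (a) holds.

**Step 3: separating the defects.** Put $E=(\bigoplus\rho_i)(D)$. The image of $z$ is Fredholm, so its polar part $w$ belongs to $E$.

The algebra $E\cap\mathcal K$ is a direct sum of elementary ideals $I_\alpha$. On the essential subspace of $I_\alpha$, the algebra $E$ acts as a multiple of an irreducible representation $\pi_\alpha$. Write
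$$1-ww^*=\sum_\alpha p_\alpha,\qquad1-w^*w=\sum_\alpha q_\alpha,$$
where the sums are finite and $p_\alpha,q_\alpha\in I_\alpha$.

If $\pi_\alpha$ is finite-dimensional, then $\pi_\alpha(w)$ has index zero, so $p_\alpha$ and $q_\alpha$ are equivalent in $I_\alpha$. Adding the corresponding partial isometry to $w$ removes both projections. This leaves the index of each component $w_i$ unchanged.

Suppose that $\pi_\alpha$ is infinite-dimensional and that $I_\alpha$ is nonzero in the $i$th coordinate. Then $\pi_\alpha$ is a subrepresentation of $\rho_i$. It is disjoint from $\nu$, so (5.1) shows that $\pi_\alpha(z^*z)-r_i^2$ is compact. This can hold for only one $i$.

Thus each remaining $p_\alpha$ and $q_\alpha$ is supported in a single coordinate. This proves (b) and (c). Finally, $\sum R_i^2\le2sR^2<s^2$, which is (d). By Proposition 4.2, $D$ is not exact. ∎

*Proof of Corollary B.* Write $A=\varinjlim D_k$ with $D_k$ exact and semiprojective. Let $B$ be a quotient of $A$ that is the closure of an increasing union of subhomogeneous subalgebras $B_j$.

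Each map $D_k\to B$ is a point-norm limit of homomorphisms into the $B_j$ [Th1, Proposition 2.5]. So every finite subset of $B$ is approximately contained in a subhomogeneous quotient of some $D_k$. These quotients have decomposition rank at most one, by Theorem A and [Wi1]. This bound passes to $B$ by local approximation.

The decomposition rank of $C_0(X)$ is $\dim X$. This proves (2) and one direction of (1). Conversely, a compact metrizable space of dimension at most one is an inverse limit of finite graphs, and their function algebras are nuclear and semiprojective [Lo].

For (3), take Villadsen's simple AH algebras with perforation [Vi]. They are not $\mathcal Z$-stable, so they have infinite decomposition rank by [Wi2]. ∎

## 6. The sphere and the torus

Homomorphisms between unital algebras are unital in this section. Recall that $\sigma:D\to D$ is *semiprojective* if, for every increasing sequence of ideals $I_k$ in an algebra $B$ and every $\phi:D\to B/\overline{\bigcup I_k}$, the map $\phi\sigma$ lifts to some $B/I_k$.

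### 6.1. A criterion for semiprojectivity

The following is an analogue of Hanner's criterion for ANRs [Ha]. Its proof uses the quasicentral approximate unit technique for asymptotic homotopy lifting; compare [CS].

**Lemma 6.1.** *Let $D$ be unital and finitely generated. Suppose there is a point-norm continuous path of endomorphisms $(\sigma_t)_{0\le t\le1/2}$ such that $\sigma_0=\mathrm{id}$ and $\sigma_t$ is semiprojective for $t>0$. Then $D$ is semiprojective.*

*Proof.* Let $F$ be the universal unital algebra on self-adjoint contractions $x_1,\dots,x_m$. Choose a surjection $q:F\to D$ with $\|q(x_i)\|\le\frac12$, and a strictly positive element $h\in\ker q$. Measure distances between homomorphisms on these generators, and put $\mu(t)=\sup_{\tau\le t}\operatorname{dist}(\sigma_\tau,\mathrm{id})$.

Let $F_\delta$ be the quotient of $F$ by the ideal generated by $(h-\delta)_+$. For $t>0$, the map $\sigma_t$ lifts to $r_t:D\to F_{\delta(t)}$ for some $\delta(t)>0$. After decreasing $\delta(t)$, we have
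$$\|r_tq(x_i)-x_i\|\le\mu(t)+t\quad\text{in }F_{\delta(t)}.$$

*Claim.* Let $B$ be separable, let $\phi:D\to B/I$, and suppose that $\psi:D\to B$ lifts $\phi\sigma_t$, where $\mu(t)\le\frac14$. Then for each $\delta>0$, the map $\phi q$ has a lift $\psi':F\to B$ within $2\mu(t)$ of $\psi q$, with $\|\psi'(h)\|\le\delta$.

To prove the claim, lift the paths $\tau\mapsto\phi\sigma_\tau q(x_i)$ to self-adjoint $y_i\in C([0,t],B)$ with
$$y_i(t)=\psi q(x_i),\qquad\|y_i(\tau)-y_i(t)\|\le2\mu(t).$$
The resulting homomorphism $F\to C([0,t],B)$ sends $h$ into $C_0([0,t),I)$.

Let $(u_j)$ be an approximate unit of $I$ that is quasicentral in $B$. Let $\widetilde B$ be the algebra of bounded sequences in $B$ that are constant modulo $I$. The formula $f\otimes b\mapsto(f(tu_j)b)_j$ defines a homomorphism $C([0,t],B)\to\widetilde B/c_0(I)$. It kills $C_0([0,t),I)$, and modulo $I$ it is evaluation at $0$.

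Lift the images of the $y_i$ to self-adjoint sequences within $2\mu(t)$ of $y_i(t)$. Their $j$th terms define the required $\psi'$ for large $j$. This proves the claim.

Apply the claim with $\delta=\delta(t')$. Then $\psi'r_{t'}$ is a lift of $\phi\sigma_{t'}$ within $2\mu(t)+\mu(t')+t'$ of $\psi$.

Now let $I=\overline{\bigcup I_k}$; as usual, we may assume that $B$ is separable. Choose $t_j\downarrow0$ with $\mu(t_1)\le\frac14$ and $\sum_j(\mu(t_j)+t_j)<\infty$. Lift $\phi\sigma_{t_1}$ to some $B/I_k$. Repeating the preceding step in this fixed algebra gives a Cauchy sequence of lifts of the maps $\phi\sigma_{t_j}$. Its limit lifts $\phi$. ∎

### 6.2. A lifting lemma for graphs

Let $Y$ be a finite graph, with a coordinate $x\in[-2,2]$ on each edge. We use the following subalgebras of $C(Y)$:

- $J_e(a)$ is the ideal $C_0((-a,a))$ on the edge $e$;
- $\mathcal P_a$ consists of the functions that are locally constant on the complement of all the intervals $(-a,a)$;
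- $\mathcal Q_a$ consists of the functions that are constant on $[-a,a]$ in each edge.

Write $\mathcal P=\mathcal P_1$ and $\mathcal Q=\mathcal Q_1$.

A homomorphism $\alpha:C(Y)\to B$ can be modified inside the edges as follows. Fix $0<a<2$, and let $A_e$ be the hereditary subalgebra generated by $\alpha(J_e(a))$. These subalgebras are mutually orthogonal. The coordinate $x$ defines a self-adjoint multiplier $h_e$ of $A_e$, and $\alpha(f)$ acts on $A_e$ as $f(h_e)$.

Given self-adjoint $k_e\in h_e+A_e$ with $\|k_e\|\le a$, put
$$\alpha^k(f)=\alpha(f)+\sum_e\big(f(k_e)-f(h_e)\big).$$
The $e$th summand belongs to $A_e$. Multiplying out shows that $\alpha^k$ is a homomorphism. It acts on $A_e$ by $f\mapsto f(k_e)$, and it agrees with $\alpha$ on $\mathcal Q_a$.

**Lemma 6.2.** *Let $I=\overline{\bigcup I_j}$ for an increasing sequence of ideals in $B$, and let dots denote images in $B/I$. Suppose that $\alpha,\beta:C(Y)\to B$ and $\dot\chi:C(Y)\to B/I$ satisfy*
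$$\dot\chi=\dot\alpha\text{ on }\mathcal Q,\qquad\dot\chi=\dot\beta\text{ on }\mathcal P .$$
*Let $0<t<1$. After replacing $B$ by some $B/I_j$, there are a lift $\chi$ of $\dot\chi$ and a unitary $w\in1+I$ such that*
$$\chi=\alpha\text{ on }\mathcal Q_{1+t},\qquad\chi=\operatorname{Ad}(w)\beta\text{ on }\mathcal P_{1-t}.$$

*Proof.* Passing to $B/I_j$ makes any given element of $I$ as small as we wish. We do this finitely many times.

**Step 1: agreement with $\alpha$.** Use the construction above with $a=1+t$. The ideal $J_e(a)$ has a strictly positive element in $\mathcal Q$, so $\dot\alpha$ and $\dot\chi$ determine the same hereditary subalgebra $\dot A_e$. Let $\dot h_e$ and $\dot k_e$ be their respective coordinate multipliers.

Since $C(Y)=\mathcal Q+\sum_eJ_e(a)$, we have $\dot k_e-\dot h_e\in\dot A_e$ and $\dot\chi=\dot\alpha^{\dot k}$. Lift $\dot k_e$ to a self-adjoint element of $h_e+A_e$, and truncate it to $[-a,a]$ by functional calculus. This gives a lift $\chi_0$ of $\dot\chi$ that agrees with $\alpha$ on $\mathcal Q_{1+t}$.

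From now on, $A_e$ and $h_e$ refer to $\chi_0$ and $a=1$. Fix numbers
$$1-t<c_0<c_1<c_2<c_3<1.$$

**Step 2: we may assume $\beta(J_e(c_1))\subset A_e$.** Fix an edge $e$. Choose $[0,1]$-valued functions $f_m,g_m\in C(Y)$, for $m\ge0$, such that:

- $f_m\in J_e(c_2)$, $f_m=1$ on $[-c_1,c_1]$, and $f_{m+1}f_m=f_{m+1}$;
- $1-g_m\in J_e(c_3)$, $g_m=0$ on $[-c_2,c_2]$, and $g_{m+1}g_m=g_{m+1}$.

Starting from $\beta_0=\beta$, define
$$a_m=\chi_0(g_m),\quad b_m=\beta_m(f_m),\quad H_m=b_ma_m-a_mb_m,\quad\beta_{m+1}=\operatorname{Ad}(\exp H_m)\beta_m .$$
Inductively, $a_mb_m$ and $H_m$ belong to $I$. Put $\delta_m=\|a_mb_m\|$ and $b'=\beta_m(f_{m+1})$. Then
$$a_{m+1}(1+H_m)b'=(a_{m+1}b_m)(a_mb')$$
has norm at most $\delta_m^2$. Since $H_m$ is skew-adjoint, $\|\exp H_m-1-H_m\|\le2\delta_m^2$. Hence $\delta_{m+1}\le3\delta_m^2$.

We may assume $\delta_0<1/6$. The products $\exp H_m\cdots\exp H_0$ then converge to a unitary $w\in1+I$. Moreover, $\chi_0(g)w\beta(f)=0$ whenever $f\in J_e(c_1)$ and $g$ vanishes on $[-c_3,c_3]\subset e$. Thus $w\beta(J_e(c_1))w^*\subset A_e$. Replace $\beta$ by $\operatorname{Ad}(w)\beta$.

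This does not disturb an edge $e'$ treated earlier. For $y\in\beta(J_{e'}(c_1))\subset A_{e'}$, we have $a_my=y$ and, inductively, $b_my=0$. So $H_my=0$, and likewise $yH_m=0$. We can therefore treat the edges in turn.

**Step 3: agreement with $\beta$ inside the edges.** Choose $\theta\in J_e(c_1)$ with $0\le\theta\le1$ and $\theta=1$ on $[-c_0,c_0]$. Put
$$k_e=\beta(x\theta)+(1-\beta(\theta))^{1/2}h_e(1-\beta(\theta))^{1/2}.$$
Then $-1\le k_e\le1$ and $k_e-h_e\in A_e\cap I$. So $\chi=\chi_0^k$ lifts $\dot\chi$ and agrees with $\alpha$ on $\mathcal Q_{1+t}$.

For $g\in J_e(c_0)$ we have $k_e\beta(g)=\beta(xg)$, and hence $\chi(f)\beta(g)=\beta(fg)$ for all $f\in C(Y)$. It follows that $\Delta=\chi-\beta$ restricts to a homomorphism $J_e(c_0)\to I$.

Take $g\in J_e(c_0)$ equal to $1$ on $[-1+t,1-t]$. We may assume $\|\Delta(g)\|<1$. For $f\in J_e(1-t)$, the identity $\Delta(f)=\Delta(f)\Delta(g)$ then forces $\Delta(f)=0$. Thus $\Delta$ vanishes on $J=\bigoplus_eJ_e(1-t)$.

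**Step 4: the vertices.** The quotient $\mathcal P_{1-t}/J$ has one copy of $\mathbb C$ for each vertex $v$. Let $f_v\in\mathcal P_{1-t}$ lift its minimal projections, and put
$$y=1+\sum_v\Delta(f_v)\beta(f_v)\in1+I .$$
For $f,g\in\mathcal P_{1-t}$ we have $\Delta(fg)=\chi(f)\Delta(g)+\Delta(f)\beta(g)$. In particular, $\Delta(f)\beta(J)=0$. Since $ff_v-f(v)f_v\in J$, it follows that
$$\chi(f)\Delta(f_v)=f(v)\Delta(f_v)-\Delta(f)\beta(f_v),\qquad\Delta(f_v)\beta(f_vf)=f(v)\Delta(f_v)\beta(f_v).$$
Therefore
$$\chi(f)y-y\beta(f)=\Delta(f)\,\beta\Big(1-\sum_vf_v^2\Big)=0 .$$
We may assume that $y$ is invertible. Its polar part is a unitary in $1+I$ that conjugates $\beta$ to $\chi$ on $\mathcal P_{1-t}$. ∎

### 6.3. The approximating algebras

**Lemma 6.3.** *Let $A$ be separable, let $D_k$ be semiprojective, and let $\pi_k:D_k\to A$ be homomorphisms. Suppose that $\Phi:A\to\prod D_k/\bigoplus D_k$ is a homomorphism whose composition with $(\pi_k)_k$ is the diagonal embedding of $A$ in $\ell^\infty(A)/c_0(A)$. Then $A$ is an inductive limit of algebras from the sequence $(D_k)$.*

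*Proof.* Fix $i$, and lift $\Phi\pi_i$ to homomorphisms $\psi_k:D_i\to D_k$ for large $k$. Then $\pi_k\psi_k\to\pi_i$ pointwise, and $\|\psi_k(x)\|\to0$ for $x\in\ker\pi_i$. Also $\operatorname{dist}(a,\pi_k(D_k))\to0$ for each $a\in A$. These are the three hypotheses of Thiel's intertwining criterion [Th1, Proposition 3.5], whose conclusion is the assertion. ∎

*Proof of Theorem C.* Both constructions use the relations
$$\chi=\alpha\text{ on }\mathcal Q,\qquad\chi=\operatorname{Ad}(v)\alpha\text{ on }\mathcal P,\tag{6.1}$$
where $\alpha,\chi$ are homomorphisms on $C(Y)$ and $v$ is a unitary. They imply
$$\|v\alpha(f)v^*-\alpha(f)\|\le2\operatorname{dist}(f,\mathcal P)+2\operatorname{dist}(f,\mathcal Q).\tag{6.2}$$
For fixed $f$, the right-hand side tends to zero as the graph is subdivided more finely.

For $0\le t\le\frac12$, let $s_t$ be the odd self-map of $[-2,2]$ that fixes $0$ and $2$, equals $1$ on $[1-t,1+t]$, and is affine on $[0,1-t]$ and $[1+t,2]$. Apply it on every edge. Then
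$$s_0=\mathrm{id},\qquad s_t^*\mathcal P\subset\mathcal P_{1-t}\subset\mathcal P,\qquad s_t^*\mathcal Q\subset\mathcal Q_{1+t}\subset\mathcal Q .$$

**A graph times a circle.** Divide each edge of a finite graph $Y$ into $k$ equal edges. Let $D_k$ be the universal unital algebra generated by $\alpha,\chi,v$ subject to (6.1) for this subdivision. It is finitely generated. The assignment
$$(\alpha,\chi,v)\mapsto(\alpha s_t^*,\chi s_t^*,v)$$
defines a path of endomorphisms $\sigma_t$ with $\sigma_0=\mathrm{id}$.

For $t>0$, the map $\sigma_t$ is semiprojective. Indeed, given a solution of (6.1) in $B/I$, lift $\alpha$ and $v$ to some $B/I_j$, using semiprojectivity of $C(Y)$ and $C(\mathbb T)$. Apply Lemma 6.2 with $\beta=\operatorname{Ad}(v)\alpha$. Then $(\alpha s_t^*,\chi s_t^*,wv)$ satisfies (6.1) and is the required lift. By Lemma 6.1, $D_k$ is semiprojective.

By (6.2), $\alpha$ and $v$ commute in $\prod D_k/\bigoplus D_k$, so they define a homomorphism $\Phi$ on $C(Y\times\mathbb T)$. Define $\pi_k$ by sending $\alpha$ and $\chi$ to the inclusion of $C(Y)$, and $v$ to the circle coordinate. Lemma 6.3 applies.

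A compact metrizable $X$ with $\dim X\le1$ is an inverse limit of finite graphs. The result for $C(X\times\mathbb T)$ follows, because the class of limits of semiprojective algebras is closed under inductive limits [Th1, Theorem 3.12].

**The sphere.** Let $Y=\mathbb R/\mathbb Z$, with vertices at the multiples of $1/k$, for $k\ge3$. Now let $D_k$ be the universal unital algebra generated by

- a positive contraction $h$,
- the entries of a unitary $v\in M_2(D_k)$, and
- the entries of a homomorphism $\chi:C(Y)\to M_2(D_k)$,

subject to (6.1) with $\alpha(f)=\operatorname{diag}(f(h),f(0))$.

The map $s_t$ also acts on $[0,1]$, and $(h,\chi,v)\mapsto(s_t(h),\chi s_t^*,v)$ defines a path of endomorphisms. Positive contractions always lift, so the preceding argument, applied in $M_2(B)$, shows that $D_k$ is semiprojective.

Work in $\prod D_k/\bigoplus D_k$, and let $f\in C_0((0,1))$. By (6.2), $v$ commutes with $\operatorname{diag}(f(h),0)$. Hence $u=v_{11}$ commutes with $f(h)$, and $v_{21}f(h)=0=f(h)v_{12}$. Since $v$ is unitary,
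$$u^*uf(h)=f(h)=f(h)uu^*.$$
It follows that $x=2h-1$ and $y=2(h-h^2)^{1/2}u$ commute, that $y$ is normal, and that $x^2+y^*y=1$. They define a homomorphism $\Phi$ on $C(S^2)$, where $S^2\subset\mathbb R\times\mathbb C$ has coordinates $x,y$.

It remains to define $\pi_k:D_k\to C(S^2)$. Send $h$ to $(1+x)/2$, and send $\chi$ to the resulting $\alpha$. Let $\varrho$ be a continuous $[0,1]$-valued function of $h$ that vanishes at $0$ and $1$ and equals $1$ on $[\frac1{4k},1-\frac1{4k}]$. Send
$$v\longmapsto\begin{pmatrix}\varrho\, y/|y|&-\sqrt{1-\varrho^2}\\ \sqrt{1-\varrho^2}&\varrho\,\bar y/|y|\end{pmatrix}.$$
This is a continuous unitary-valued function on $S^2$. Where $\varrho=1$ it is diagonal, and where $\varrho<1$ every $\alpha(f)$ with $f\in\mathcal P$ is scalar. So (6.1) holds.

Finally, $\pi_k$ sends $2h-1$ to $x$, and sends $2(h-h^2)^{1/2}v_{11}$ to $\varrho y$, which converges uniformly to $y$. Lemma 6.3 completes the proof. ∎
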